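# A 1.513-Approximation for Prize-Collecting TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.51296-approximation for the metric prize-collecting traveling salesperson problem, relative to its natural LP relaxation. The best previous ratio was 1.55576, due to Li, who improved the 1.599 of Blauth, Klein and Nägele. Guided by a laminar optimal dual solution, our parity correction may delete paths of the sampled tree and may collect vertices that the tree missed.

## 1. Introduction

In the prize-collecting TSP (PCTSP) we are given a metric $c$ on a finite set $V$, a root $r\in V$, and penalties $\pi_v\ge0$. We seek a closed walk through $r$, possibly trivial, that minimizes its length plus the penalties of the unvisited vertices. Write $c(x)=\sum_e c_ex_e$ and $y_r=1$, and let LP denote the value of

$$
\min\Big\{c(x)+\sum_v\pi_v(1-y_v)\ :\ x(\delta(S))\ge 2y_v\ \ (v\in S\subseteq V\setminus\{r\}),\ \ x\ge0,\ \ 0\le y\le1\Big\}. \tag{1}
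$$

The relaxation in [BKN] and [Li1] also has degree constraints. Its value is at least LP, so our guarantee holds relative to it as well.

**Previous results.** The approximation ratio was successively improved from 2.5 [BGSW] to 2 [GW], about 1.979 [ABHK], 1.915 [Go], 1.774 [BN] and 1.599 [BKN]. The best previous ratio we know of is Li's LP-relative **1.55576** from September 2026 [Li1].

**Theorem 1.** *There is a deterministic polynomial-time algorithm for PCTSP that returns a solution of cost at most $1.51296\cdot\mathrm{LP}$.*

This closes more than three quarters of the gap between Li's ratio and the Christofides–Serdyukov ratio $3/2$ for TSP. We do not reach $3/2$.

Li [Li2] proved that, for every fixed $\varepsilon>0$, a polynomial-time $\rho$-approximation for PCTSP gives a polynomial-time $(\rho+\varepsilon)$-approximation for its $s$–$t$ path version, Prize-Collecting Stroll. Hence we also improve the ratio $1.55576+\varepsilon$ for that problem.

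**Corollary 2.** *Prize-Collecting Stroll has a polynomial-time $1.513$-approximation.*

**Approach.** As in [BKN, Li1], we sample a tree from an LP solution and correct its parities. There are three new ingredients.

1. An optimal dual solution lets us discard components that are disconnected from the root, because their length pays for their penalties (Section 2).
2. This yields disjoint paths of the tree that the parity correction may delete at additive prices (Section 4). The deletions pay for repairing odd branching vertices (Section 5).
3. The parity correction is a $b$-matching that passes at most once through each maximal dual set missed by the tree. Such a passage also collects penalties, at no extra expected length (Section 6).

Several ideas come from earlier work.

- The tree construction follows [BFJ, PS, BN], and cores of trees are from [BKN].
- Li [Li1] joined odd core vertices to vertices with large $y$-value, averaged over a threshold, and charged these edges to the part of the tree outside the core. Section 5 refines this argument.
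- Deleting edges in connection with parity correction appears in [MS, SvZ].
- Randomly doubling the branches that hang off a path appears in [BN].
- Laminar duals and relaxed connectivity are central to [STV].

### Two standard tools

A *splitting* at a vertex $z$ removes weight $\varepsilon$ from each of two edges $uz,zv$ and adds an edge $uv$ of weight $\varepsilon$. The two edges may coincide, and loops are discarded.

**Tool A** (splitting off [Ma, Fr]; see [BKN, §2] for the algorithmic form). *Given a multigraph with nonnegative rational weights, a root $r$ and a vertex $z\ne r$, one can find in polynomial time splittings that isolate $z$ and preserve the minimum $r$–$v$ cut value for all $v\ne r,z$.*

If the weights are scaled to be integral with even degrees, the splittings can be taken integral. So repeated use keeps encoding lengths polynomial.

**Tool B** (Edmonds). *Given a multigraph and nonnegative integers $b_v$, let $z\ge 0$ be rational with $z(\delta(v))\le b_v$ for all $v$ and $z(\delta(U))\ge1$ whenever $b(U)$ is odd. In polynomial time one can write $z$ as a convex combination of nonnegative integer vectors $M$ with $M(\delta(v))\le b_v$ and $M(\delta(v))\equiv b_v \pmod 2$ for all $v$.*

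When all degree constraints are equations, this is the perfect $b$-matching polytope theorem [Sch, Ch. 31] together with algorithmic Carathéodory [GLS]. To reduce to that case, attach to each $v$ a triangle $vv'v''$ with $b_{v'}=b_{v''}=N$ for a large integer $N$. Give $vv'$ and $vv''$ weight $s=(b_v-z(\delta(v)))/2$, and give $v'v''$ weight $N-s$.

## 2. The LP solution and its dual

Compute an optimal solution $(x,y)$ of (1). We may assume that $x(\delta(v))=2y_v$ for every $v\neq r$. To achieve this, attach a colocated copy of $v$ by an edge of weight $2y_v$, isolate $v$ by Tool A, and let the copy replace $v$. This keeps feasibility and increases neither the cost nor any other degree.

Vertices with $y_v=0$ are now isolated. We delete them and pay their penalties, as the LP does. The remaining solution is optimal for the remaining instance, so from now on $y>0$.

For a nonempty set $S$ define
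$$\eta_S=\max_{v\in S}y_v,\qquad \operatorname{top}(S)=\{v\in S:y_v=\eta_S\}.$$

**Lemma 3.** *In polynomial time one can find a laminar family $\mathcal L$ of subsets of $\{v:y_v<1\}$, containing all singletons of this set, and weights $w_S\ge0$ such that:*

- *(a) $x(\delta(S))=2\eta_S$ for all $S\in\mathcal L$.*
- *(b) $c_e\ge\sum_{S\in\mathcal L:\,e\in\delta(S)}w_S$ for every edge $e$. Equality holds if $x_e>0$ and some member of $\mathcal L$ contains both ends of $e$.*
- *(c) There are numbers $\theta_{S,v}\ge0$, for $S\in\mathcal L$ and $v\in\operatorname{top}(S)$, with $\sum_v\theta_{S,v}=2w_S$ for all $S$, and $\sum_S\theta_{S,v}=\pi_v$ whenever $y_v<1$.*

*Proof.* The dual of (1) has variables $\beta_v\ge0$ and $\theta_{S,v}\ge0$ for $v\in S\subseteq V\setminus\{r\}$. It maximizes $\sum_{v\ne r}(\pi_v-\beta_v)$ subject to
$$
\sum_S\theta_{S,v}+\beta_v\ge\pi_v,\qquad \operatorname{load}(e):=\tfrac12\sum_{S:\,e\in\delta(S)}\ \sum_{v\in S}\theta_{S,v}\le c_e .
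$$
Take an optimal solution. Keeping $\beta$ and all sums $\sum_S\theta_{S,v}$ fixed, minimize the total load over all edges of the complete graph, subject to the load constraints. Both linear programs have polynomially many constraints, and their duals can be separated by minimum cut computations. The ellipsoid method therefore finds solutions of polynomial support [GLS].

Suppose $\theta_{S,v},\theta_{S',v'}>0$, where $S$ and $S'$ intersect and neither contains the other.

- If $v\in S'$, shift a small amount from these two pairs to $(S\cap S',v)$ and $(S\cup S',v')$. The case $v'\in S$ is symmetric.
- Otherwise, shift it to $(S\setminus S',v)$ and $(S'\setminus S,v')$.

No load increases. In the first case the load decreases between $S\setminus S'$ and $S'\setminus S$. In the second it decreases between $S\cap S'$ and $r$. This contradicts minimality, so the sets in the support form a laminar family.

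Put $w_S=\frac12\sum_v\theta_{S,v}$. Let $\mathcal L$ consist of the support sets with $\eta_S<1$, together with any missing singletons, which get weight zero. Complementary slackness gives three facts.

- If $\theta_{S,v}>0$, then $x(\delta(S))=2y_v$, and hence $v\in\operatorname{top}(S)$.
- If $0<y_v<1$, then $\sum_S\theta_{S,v}=\pi_v$.
- If $x_e>0$, then $\operatorname{load}(e)=c_e$.

The first two and the degree equations give (a) and (c). The inequality in (b) follows from dual feasibility. If both ends of $e$ lie in $S\in\mathcal L$, every support set separating them is a subset of $S$ and so belongs to $\mathcal L$. The third fact then gives the equality in (b). ∎

By (c),
$$
\mathrm{LP}=c(x)+\sum_{S\in\mathcal L}2w_S(1-\eta_S). \tag{2}
$$

A multigraph $H$ on $V$ **serves** $S\in\mathcal L$ if every vertex of $\operatorname{top}(S)$ is connected in $H$ to some vertex outside $S$.

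**Lemma 4.** *Suppose that all degrees of $H$ are even and that $H$ connects every vertex with $y_v=1$ to $r$. Then an Euler tour of the component $C$ containing $r$ is a PCTSP solution of cost at most*
$$
c(H)+\sum_{S\in\mathcal L\text{ not served by }H}2w_S .
$$

*Proof.* By Lemma 3(c), the penalty is at most the sum of $2w_S$ over the sets $S$ that have a top vertex outside $C$. If such a set is served, then $H-C$ has an edge in $\delta(S)$. Since all degrees are even, it has at least two. By Lemma 3(b), the served sets therefore contribute at most $c(H-C)$. ∎

## 3. Random trees

Regard an edge of weight $\xi$ as two opposite arcs, each of *capacity* $\xi/2$. A random arborescence, directed away from the root, **fits** a weighted graph if it uses each arc with probability at most its capacity and contains each vertex $v$ with probability exactly $y_v$.

A vertex is *below* a tree arc if it is the head of the arc or a descendant of the head. The **level** of the arc is the largest $y$-value below it. For an arc multiset $A$, let $\operatorname{in}_A(U)$ and $\operatorname{out}_A(U)$ count the arcs entering and leaving $U$.

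### The insertion step

Let $z$ be a non-root vertex with minimum $y$-value and weighted degree $2y_z$. Suppose that $z$ has been split off and that a random arborescence $T$ fits the resulting graph. We turn it into one that fits the graph before the splittings.

The capacity of an arc $(u,v)$ consists of an old part and of parts created by splittings at $z$. Assign the occurrences of the arc to these parts without exceeding their capacities. An occurrence assigned to a newly created part is called *marked*.

**Rerouting.** Suppose an outcome has marked arcs $(u_1,v_1),\dots,(u_k,v_k)$ with $k\ge1$. Number them so that the first has maximum level and, subject to that, minimum depth. Replace them by
$$(u_1,z),\ (z,v_1),\dots,(z,v_k).$$
The path from the root to $u_1$ has no marked arc, so the result is an arborescence. The capacities before the splittings are respected.

**Adding leaves.** The arcs entering $z$ have total unused capacity $y_z-\Pr[z\in T]$. If $(u,z)$ has unused capacity $s$, then
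$$
\Pr[u\in T,\ z\notin T]\ \ge\ y_u-\Pr[z\in T]\ \ge\ y_z-\Pr[z\in T]\ \ge\ s .
$$
So we can add $(u,z)$ to outcomes of total probability $s$ that contain $u$ but not $z$. Doing this for each arc entering $z$ in turn gives $\Pr[z\in T]=y_z$.

Filling one capacity part, or one arc $(u,z)$, requires dividing at most one outcome into two. Hence the support grows by only an additive polynomial.

### The main tree

For an arborescence $T$ and $t\in(0,1]$, define:

- $W_t=\{v:y_v<t\}$;
- the *core* $K_t$, consisting of the arcs of $T$ of level at least $t$;
- $P_t=T\setminus K_t$;
- $\operatorname{ex}_t(v)=\operatorname{out}_{K_t}(v)-\operatorname{in}_{K_t}(v)$ for $v\in W_t$.

No vertex of $W_t$ is a leaf of the core. Thus $\operatorname{ex}_t(v)\ge0$, and $\operatorname{ex}_t(v)\ge1$ if $v$ has odd degree in $K_t$.

**Lemma 5.** *In polynomial time one can construct an explicit distribution of arborescences $T$ that fits $x$ and has the following properties.*

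- *(a) For each $S\in\mathcal L$, either $T$ misses $S$, or $T$ enters $S$ exactly once and contains $\operatorname{top}(S)$. The second event has probability $\eta_S$.*
- *(b) $\mathbb E\operatorname{out}_T(U)\le\mathbb E\operatorname{in}_T(U)=x(\delta(U))/2$ for all $U\subseteq V\setminus\{r\}$.*
- *(c) For each $t$ there is a random family $\Gamma_t$ of directed paths, jointly distributed with $T$, as follows. Each path starts in $V(T)\setminus W_t$ and has all its other vertices in $W_t$. Exactly $\operatorname{ex}_t(v)$ paths end at each $v\in W_t$. The expected number of paths using an arc $e$ is at most $\Pr[e\in P_t]$.*

The paths in (c) need not lie in $T$. They are used only in the analysis.

*Proof.* Split off all non-root vertices in nondecreasing order of $y$, merging parallel edges. Degrees never increase and connectivity to $r$ is preserved, so each remaining vertex $v\neq r$ keeps degree $2y_v$. Start with the tree $\{r\}$ and insert the vertices in reverse order.

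The capacity entering $v\ne r$ is $y_v=\Pr[v\in T]$. Hence every arc not entering $r$ is used to full capacity, which proves (b).

For $S\in\mathcal L$ and $a\in\operatorname{top}(S)$, we have $\operatorname{in}_T(S)\ge\mathbf 1[a\in T]$. Both sides have expectation $\eta_S$, so they are equal in every outcome. This proves (a).

For (c), consider the moment when exactly the vertices outside $W_t$ have been inserted. From then on we maintain a random arc multiset $L$ such that:

1. $L$ contains the current core $K_t$;
2. the expected multiplicity of each arc in $L$ is at most its current capacity;
3. $\operatorname{in}_L(v)=\operatorname{out}_L(v)$ for $v\in W_t$, and every vertex outside $W_t$ incident with $L$ belongs to $T$.

Initially take $L=T$. When $z\in W_t$ is inserted, the core arcs in $L$ inherit their assignment to capacity parts from $T$. Assign the other copies of each arc at random, in proportion to the capacity that the core arcs leave unused in each part. By property 2, no part is exceeded. Replace every marked copy $(u,v)$ in $L$ by $(u,z),(z,v)$. This preserves properties 2 and 3.

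To check property 1, compare levels before and after the insertion.

- The level of $(z,v_i)$ is at most the old level of $(u_i,v_i)$.
- The level of $(u_1,z)$ is at most the old level of $(u_1,v_1)$, by the choice of that arc.
- An unmarked arc gains descendants other than $z$ only if it lies on the path from the root to $u_1$. Its level was then already at least that of every marked arc. Since $y_z$ is minimum, no unmarked arc increases in level.
- An added leaf arc has level $y_z<t$.

So the new core is contained in the new $L$.

At the end, in-degree minus out-degree in $L\setminus K_t$ equals $\operatorname{ex}_t(v)\ge0$ at each $v\in W_t$. Flow decomposition gives paths in $L\setminus K_t$ with the required endpoints, using each arc copy at most once. For an arc $e$ with head in $W_t$, the expected multiplicity in $L\setminus K_t$ is at most $\Pr[e\in T]-\Pr[e\in K_t]=\Pr[e\in P_t]$. ∎

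### Trees inside a set of $\mathcal L$

**Lemma 6.** *Let $S\in\mathcal L$. Let $(e,e')$ be an explicitly given random pair of edges of $\delta(S)$, in which each coordinate equals $g$ with probability $x_g/(2\eta_S)$. The coordinates may be arbitrarily correlated and may coincide. In polynomial time one can construct a jointly distributed tree $\Theta$, with all vertices in $S$, such that:*

- *$\Theta$ contains the ends of $e$ and $e'$ that lie in $S$;*
- *$\Pr[g\in\Theta]\le x_g/\eta_S$ for every edge $g$ inside $S$;*
- *$\Pr[\operatorname{top}(Z)\subseteq V(\Theta)]=\eta_Z/\eta_S$ for every $Z\in\mathcal L$ with $Z\subseteq S$.*

*Proof.* Contract $V\setminus S$ to a root $\rho$. Divide the edge weights and the $y$-values in $S$ by $\eta_S$. Label each edge at $\rho$ by the edge of $\delta(S)$ that it represents.

Fix $a\in\operatorname{top}(S)$ and split off the vertices of $S\setminus\{a\}$ in nondecreasing order of $y$. A new edge at $\rho$ inherits the label of the edge at $\rho$ from which it was made. Edges with different labels are not merged.

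The degree of $\rho$ and the minimum $\rho$–$a$ cut value both equal 2. Since the latter is preserved, no loop at $\rho$ is ever discarded. Thus the final graph has, for each $g\in\delta(S)$, an edge $\rho a$ with label $g$ and weight $x_g/\eta_S$.

Regard arcs entering $\rho$ as entering a separate sink $\rho'$, which has $y$-value 0 for the purpose of levels. Start with the arborescence $\rho\to a\to\rho'$, with its two arcs labeled $e$ and $e'$. This uses every arc exactly to capacity. Now insert the vertices in reverse order.

The arc leaving $\rho$ has maximum level and minimum depth, so it is chosen as $(u_1,v_1)$ whenever it is marked. No leaf is ever attached to $\rho$, because its total outgoing capacity 1 is already used. So $\rho$ always has exactly one outgoing arc, labeled $e$. Likewise, $\rho'$ remains a leaf whose incoming arc is labeled $e'$.

Delete $\rho$ and $\rho'$ to obtain $\Theta$. The first two properties follow. The capacity entering $Z$ is $\eta_Z/\eta_S$, so $\Theta$ meets $Z$ with at most this probability. Each top vertex of $Z$ is present with exactly this probability, which proves the third property. ∎

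## 4. Paths that may be deleted

Fix an outcome $T$ of Lemma 5. For an arc $e$, let $w^-(e)$ and $w^+(e)$ be the total weights of the sets of $\mathcal L$ that $e$ enters and leaves, respectively.

An arc $e$ of $T$ is **protected** if some $S\in\mathcal L$ contains its tail and has a top vertex below $e$. Since $T$ enters $S$ only once, the whole path from the tail to that top vertex then lies in $S$. An arc is **free** if it is not protected and has level less than 1.

For each free arc $e$, consider the directed paths of $T$ that start with $e$ and continue with zero or more protected arcs. Let $Q_e$ be one that maximizes $\sum_{f\in Q_e}w^+(f)$. We call $Q_e$ a **switch**. Each switch contains exactly one free arc, namely its first, so distinct switches are arc-disjoint. The **price** of a switch $Q$, which may be negative, is
$$
\sigma(Q)=\sum_{f\in Q}\big(2w^-(f)-c_f\big).
$$

**Lemma 7.** *Delete any collection of switches from $T$. Every vertex with $y_v=1$ remains connected to $r$. Every $S\in\mathcal L$ that $T$ meets, and whose entering arc is not deleted, is served by the remaining forest.*

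*Proof.* All arcs of a switch have level less than 1, which gives the first claim.

For the second, consider the path from the arc entering $S$ to a top vertex of $S$. All its arcs after the first are protected. A switch begins with a free arc, so a switch containing any arc of this path also contains the entering arc. Hence the path survives. ∎

Thus the price of a switch accounts both for the length saved and for the sets that may become unserved.

## 5. Partial parity correction

For $t\in(0,1]$, define a collection $J_t$ of operations on $T$:

1. Delete $Q_e$ for every free arc $e\in P_t$.
2. Add a second copy of every remaining arc of $P_t$.
3. Join each $v\in W_t$ of odd degree in $K_t$ to a nearest vertex of $V(T)\setminus W_t$, breaking ties in a fixed way.

After these operations each original arc of $P_t$ has been deleted or doubled. So **every vertex of $W_t$ has even degree**. Let $\operatorname{cost}(J_t)$ be the total price of the deleted switches plus the length of the added edges.

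**Lemma 8.** $\displaystyle \mathbb E\operatorname{cost}(J_t)\le\sum_{S\in\mathcal L:\ \eta_S<t}2w_S\eta_S.$

*Proof.* We drop the subscript $t$. Call $S\in\mathcal L$ *low* if $\eta_S<t$. The maximal low sets, called *blocks*, partition $W$.

Let $\psi(v)$ be the total weight of the low sets containing $v$. Let $\kappa(e)$ be the total weight of the low sets separating the ends of $e$. Define
$$
\ell(u,v)=c_{uv}+\psi(u)-\psi(v).
$$
This function is nonnegative by Lemma 3(b), and it satisfies the directed triangle inequality.

**Step 1: rewriting the cost.** If an arc $e=(u,v)\in P$ enters a set of $\mathcal L$, the top vertices of that set are below $e$, so the set is low. Hence $2w^-(e)=\kappa(e)+\psi(v)-\psi(u)$, which gives
$$2w^-(e)-c_e=\kappa(e)-\ell(e).$$

If $e\in P$ is protected, the protecting set is low and contains both ends of $e$. Every set of $\mathcal L$ separating these ends is then low too. Lemma 3(b) gives $c_e=\kappa(e)$ and $\ell(e)=2w^+(e)$.

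In particular, for a free arc $e\in P$, the switch $Q_e$ has maximum $\ell$-length among its candidate paths. If $e$ enters $S\in\mathcal L$, the path from $e$ to any top vertex of $S$ is a candidate. Therefore
$$
\ell(Q_e)\ge\ell(u,a)\quad\text{if }e=(u,v)\in P\text{ is free, enters }S\in\mathcal L,\text{ and }a\in\operatorname{top}(S). \tag{3}
$$

Put
$$
D=\sum_{e\in P\text{ free}}\ell(Q_e),\qquad G=\sum_{\gamma\in\Gamma}\ell(\operatorname{start}\gamma,\operatorname{end}\gamma).
$$
All doubled arcs are protected, so operations 1 and 2 cost $\kappa(P)-D$. By Lemma 5(c), operation 3 costs at most
$$\sum_{\gamma\in\Gamma}c(\operatorname{start}\gamma,\operatorname{end}\gamma)=G+\sum_{v\in W}\operatorname{ex}(v)\psi(v).$$
Adding these and expanding $\kappa$ and $\psi$,
$$
\operatorname{cost}(J)\le G-D+\sum_{S\text{ low}}w_S\big(\operatorname{in}_P(S)+\operatorname{out}_P(S)+\operatorname{out}_K(S)-\operatorname{in}_K(S)\big).
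$$
The expression in parentheses is at most $\operatorname{in}_T(S)+\operatorname{out}_T(S)$, whose expectation is at most $2\eta_S$. It remains to prove $\mathbb EG\le\mathbb ED$.

**Step 2: arcs entering blocks.** Call an arc *outer* if it enters a block. Every outer arc of $P$ is free, because a protected arc of $P$ lies inside a low set.

For a vertex $v$ in a block $B$, and for an outer arc $e$ entering $B$, define
$$
\varphi(v)=\min_{a\in\operatorname{top}(B)}\ell(a,v),\qquad R(e)=\max_{a\in\operatorname{top}(B)}\ell(\operatorname{tail}e,a).
$$
Set $\varphi=0$ outside $W$.

Consider a path of $\Gamma$ with outer arcs $e_1,\dots,e_k$, in order. Let $u_i$ be the tail of $e_i$, and let $u_{k+1}$ be the end of the path. Then $u_1$ is its start, and $u_{i+1}$ lies in the block entered by $e_i$. By the triangle inequality, $\ell(u_i,u_{i+1})\le R(e_i)+\varphi(u_{i+1})$. Summing and using Lemma 5(c),
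$$
\mathbb EG\le\mathbb E\Big[\sum_{e\in P\text{ outer}}R(e)+\sum_{e\in P\text{ outer}}\varphi(\operatorname{tail}e)+\sum_{v\in W}\operatorname{ex}(v)\varphi(v)\Big].
$$
By (3), the first sum is at most the contribution of the outer arcs to $D$. So it suffices to prove, for each block $B$,
$$
\mathbb E\Big[\sum_{e\in P\text{ leaving }B}\varphi(\operatorname{tail}e)+\sum_{v\in B}\operatorname{ex}(v)\varphi(v)\Big]\le\mathbb E\sum_{\substack{e\in P\text{ free}\\ \text{both ends in }B}}\ell(Q_e). \tag{4}
$$

**Step 3: inside a block.** Fix $\tau\ge0$. Call a set $S\in\mathcal L$ with $S\subseteq B$ *far* if some $a\in\operatorname{top}(S)$ has $\varphi(a)>\tau$. Let $U_\tau$ be the union of the far sets; it does not depend on $T$. Since $\mathcal L$ contains the singletons, $U_\tau$ contains every $v\in B$ with $\varphi(v)>\tau$. We use the following observation.

> If $S\in\mathcal L$, $S\subseteq B$, has a top vertex in $U_\tau$, then $S$ is contained in a far set.

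Indeed, let $S'$ be a far set containing that vertex. By laminarity, either $S\subseteq S'$ or $S'\subseteq S$. In the second case $\operatorname{top}(S')\subseteq\operatorname{top}(S)$, so $S$ itself is far.

The block $B$ is not far, since $\varphi$ vanishes on $\operatorname{top}(B)$. By the observation, $\operatorname{top}(B)\cap U_\tau=\emptyset$.

Let $N_\tau$ count the free arcs of $P$ that enter $U_\tau$ from $B\setminus U_\tau$. Any other arc $e\in P$ entering $U_\tau$ is of one of two kinds.

- It enters $B$. Then the top vertices of $B$ lie below $e$ and outside $U_\tau$.
- It is protected by a set $S\subseteq B$. This set contains the tail of $e$, so $S\not\subseteq U_\tau$. By the observation, the top vertex of $S$ below $e$ lies outside $U_\tau$.

In both cases a path of $P$ continues from $e$, within $B$, to a vertex outside $U_\tau$. Map $e$ to the first arc on this path that leaves $U_\tau$. This map is injective: we recover $e$ by walking toward the root until we meet an arc entering $U_\tau$. Its image consists of arcs with head in $B$. Consequently,
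$$
N_\tau\ge\operatorname{in}_P(U_\tau)-\operatorname{out}_P(U_\tau)+\big|\{e\in P\text{ from }U_\tau\text{ to }V\setminus B\}\big| .
$$
By Lemma 5(b),
$$
\mathbb E[\operatorname{in}_P(U_\tau)-\operatorname{out}_P(U_\tau)]\ge\mathbb E[\operatorname{out}_K(U_\tau)-\operatorname{in}_K(U_\tau)]=\mathbb E\sum_{v\in U_\tau}\operatorname{ex}(v).
$$
Each $v\in B$ belongs to $U_\tau$ for all $\tau<\varphi(v)$, and $\operatorname{ex}(v)\ge0$. So $\mathbb E\int_0^\infty N_\tau\,d\tau$ is at least the left side of (4).

Conversely, suppose an arc $e$ with tail $u$ is counted in $N_\tau$. Then $u\notin U_\tau$, and $e$ enters a far set, which has a top vertex $a$ with $\varphi(a)>\tau$. By (3),
$$
\varphi(u)\le\tau<\varphi(a)\le\varphi(u)+\ell(u,a)\le\varphi(u)+\ell(Q_e).
$$
Thus $e$ is counted only for $\tau$ in an interval of length $\ell(Q_e)$. Hence $\mathbb E\int_0^\infty N_\tau\,d\tau$ is at most the right side of (4). This proves (4) and the lemma. ∎

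## 6. Rounding

Fix a rational $\lambda\in[1,2]$ and sample $T$ from Lemma 5. Call the maximal sets of $\mathcal L$ missed by $T$ **holes**. They partition $V\setminus V(T)$.

### The auxiliary graph

The nodes are the vertices of $T$, one node for each hole, and two nodes $q,q'$ for each switch. There are three separate classes of edges.

- **LP edges.** Take the support of $x$, contract each hole, and discard loops. Each edge keeps its identity and its cost $c_e$.
- **Repair edges.** Join every two vertices $u,v$ of $T$ by an edge of cost $c_{uv}$.
- **Switch edges.** For a switch $Q$ from $u$ to $v$, add the path $u,q,q',v$. Give $uq$ cost $\sigma(Q)$ and the other two edges cost zero.

Encode $J_t$ as an integer vector $\chi_t$ on this graph. Its added edges become repair edges. A deleted switch is represented by the edges $uq$ and $q'v$, and every other switch by $qq'$. Then $\chi_t$ has cost $\operatorname{cost}(J_t)$. Define
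$$
z=\frac\lambda2\,x+\lambda\int_0^{1/\lambda}\chi_t\,dt,
$$
where the first term is placed on the LP edges. The integral is a finite sum, because $J_t$ changes only when $t$ passes a value $y_v$.

Set $b=2$ at hole nodes and $b=1$ at switch nodes. For $v\in V(T)$, choose an integer $b_v\ge z(\delta(v))$ with the parity of $\deg_T(v)$.

**Lemma 9.** *The vector $z$ satisfies the hypotheses of Tool B.*

*Proof.* Switch nodes have degree 1, and a hole $S$ has degree $\lambda\eta_S\le2$. So the degree bounds hold.

Let $b(U)$ be odd. The total of $b$ is even, so by complementing we may assume $r\notin U$. Let $\eta$ be the largest $y$-value in $U\cap V(T)$, or 0 if this set is empty. By (1), the LP edges contribute at least $\lambda\eta$ to $z(\delta(U))$.

For $t>\eta$ we have $U\cap V(T)\subseteq W_t$. Then the degree of $\chi_t$ has the parity of $b$ at every node of $U$, so $\chi_t(\delta(U))\ge1$. Therefore
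$$z(\delta(U))\ge\lambda\eta+(1-\lambda\eta)^+\ge1,$$
where $s^+=\max\{s,0\}$. ∎

### Constructing the tour

Use Tool B to sample an integer vector $M$ with $\mathbb E[M\mid T]=z$. For each switch, $M$ contains either $qq'$ or both of $uq$ and $q'v$. Build a multigraph $H$ on $V$ as follows.

1. Start with $T$. Delete each switch for which $M$ contains $uq$ and $q'v$.
2. Add the LP edges and repair edges of $M$, with their original endpoints and their multiplicities.
3. Complete each hole of degree 2 in $M$, as described next.

Condition on $T$, and let $S$ be a hole. Its degree in $M$ is 0 or 2, so it is 2 with probability $\lambda\eta_S/2$. In that event, list its two edges in uniformly random order as $(e,e')$. Conditional on the event, each coordinate equals $g\in\delta(S)$ with probability
$$\frac{\lambda x_g/4}{\lambda\eta_S/2}=\frac{x_g}{2\eta_S}.$$
Apply Lemma 6 to this distribution, and sample $\Theta$ conditional on the actual pair. Let $A$ be the path in $\Theta$ between the ends of $e$ and $e'$ in $S$; it may be trivial. Toss a fair coin.

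- On tails, add $A$.
- On heads, add $A$ and two copies of every other edge of $\Theta$. Declare **collected** every $Z\in\mathcal L$ with $Z\subseteq S$ and $\operatorname{top}(Z)\subseteq V(\Theta)$.

Both choices make all degrees in $S$ even, and their average length is $c(\Theta)$. Every collected set is served, because $\Theta$ is joined by $e$ to a vertex outside $S$.

Deleting a switch changes parity exactly at its two ends. By the choice of $b$, all vertices of $T$ therefore have even degree in $H$ as well.

We output an Euler tour of the component of $H$ containing $r$, shortcut to a cycle. By Lemmas 4 and 7, its PCTSP cost is at most
$$
F:=c(T)+\operatorname{cost}(M)+c(\text{edges added inside holes})+\sum_{\substack{Z\in\mathcal L\text{ missed by }T\\ \text{and not collected}}}2w_Z . \tag{5}
$$
Sets that $T$ meets but $H$ does not serve are paid for by the switch prices in $\operatorname{cost}(M)$.

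## 7. Proof of Theorem 1

We bound the terms of (5) in expectation.

**The tree.** Since $T$ fits $x$, we have $\mathbb E\,c(T)\le c(x)$.

**LP edges and edges inside holes.** Condition on $T$. An LP edge $g$ has expected multiplicity $\lambda x_g/2$. An edge $g$ inside a hole $S$ has expected multiplicity at most
$$\frac{\lambda\eta_S}{2}\cdot\frac{x_g}{\eta_S}=\frac{\lambda x_g}{2}.$$
These two classes of edges are disjoint, so together they cost at most $\frac\lambda2c(x)$.

**Repair edges and switches.** By Lemma 8, their expected cost is
$$
\lambda\int_0^{1/\lambda}\mathbb E\operatorname{cost}(J_t)\,dt\le\sum_{S\in\mathcal L}2w_S\,\eta_S(1-\lambda\eta_S)^+ .
$$

**Missed sets.** A set $Z\in\mathcal L$ is missed with probability $1-\eta_Z$. Given a tree that misses it, $Z$ lies in a unique hole $S$. It is then collected with probability
$$
\frac{\lambda\eta_S}{2}\cdot\frac12\cdot\frac{\eta_Z}{\eta_S}=\frac{\lambda\eta_Z}{4}.
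$$

Adding the four bounds gives
$$
\mathbb EF\le\Big(1+\frac\lambda2\Big)c(x)+\sum_{S\in\mathcal L}2w_S\Big[(1-\eta_S)\Big(1-\frac{\lambda\eta_S}4\Big)+\eta_S(1-\lambda\eta_S)^+\Big].
$$
By (2), this is at most $(1+\lambda/2)\,\mathrm{LP}$ provided that, for all $\eta\in(0,1)$,
$$
\eta(1-\lambda\eta)^+\le\frac\lambda4(1-\eta)(2+\eta).
$$
This is trivial when $\lambda\eta\ge1$. Otherwise it is equivalent to
$$
\lambda\Big(3\eta+\frac2\eta-1\Big)\ge4 .
$$
Since $3\eta+2/\eta\ge2\sqrt6$, it holds whenever $\lambda\ge4/(2\sqrt6-1)=1.025909\ldots$ Taking $\lambda=1.02592$ gives
$$\mathbb EF\le1.51296\cdot\mathrm{LP}.$$

**Derandomization.** The distributions of $T$, of $M$ given $T$, and of the trees in Lemma 6 all have polynomial support and are computed in polynomial time. Enumerate all pairs $(T,M)$.

For a fixed pair, (5) is a constant plus one term for each hole, and that term depends only on the hole's tree $\Theta$ and coin. For each hole of degree 2, minimize its term over both coin outcomes and all listed trees for its pair of edges. The smallest resulting value of (5) is at most $\mathbb EF$, and we return the corresponding tour. ∎
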